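# Learning with Semi-Definite Programming: exact excess risk from a sharp Gaussian comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chrétien, Cucuringu, Lecué and Neirac bound the excess risk of a semi-definite programming (SDP) estimator by a complexity fixed point. Their bound is one-sided, and it is not sharp when signal and noise have the same order. We determine the excess risk to leading order in that regime.

Our main result is that a Wigner noise term $\langle W,Z\rangle$ can be replaced by the nuclear norm $2\|ZG\|_*$, where $G$ is a thin Gaussian matrix, without changing the optimal value to leading order. The mean matrix needs no structure, and the constraints covered include those of community detection, signed clustering, synchronization and MAX-CUT. We solve the reduced problem for $\mathbb Z_2$ and $U(1)$ synchronization. This proves the error formula predicted by Javanmard, Montanari and Ricci-Tersenghi, at every signal-to-noise ratio and for non-Gaussian noise. We deduce exact misclassification rates for two-community block models of diverging degree, and the asymptotic excess risk of angular synchronization at every noise level.

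## 1 Introduction

The error of an SDP estimator is well understood when the signal dominates the noise. When the two are comparable, the solution stays a macroscopic distance from the truth, and its precise description has come from non-rigorous methods. This paper gives a rigorous description. We first review earlier work and fix the setting.

### 1.1 Historical background

**General bounds.** Guédon and Vershynin [14] analysed SDP estimators through Grothendieck's inequality. Chrétien, Cucuringu, Lecué and Neirac [8] gave a general localized bound, recalled in (1.2) below. Lecué and Neirac [18] extended it to regularized and robust procedures. All of these are upper bounds.

**Diverging signal-to-noise ratio.** Fei and Chen [12] obtained the optimal error exponent for $\mathbb Z_2$ synchronization and two-community block models. Gao and Zhang [13] obtained the sharp constant for phase synchronization with additive Gaussian noise. For logarithmically many communities, Guo, Fang and Lu [15] recently found the tightness boundary, the error exponent and the leading optimal value.

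**Bounded signal-to-noise ratio.** For a real Gaussian matrix with a spike of strength $\lambda$, Montanari and Sen [20] proved that the normalized SDP value tends to $2$ below $\lambda=1$ and stays above $2$ beyond it. Javanmard, Montanari and Ricci-Tersenghi [16] used the cavity method to predict the exact error for $\lambda>1$. To our knowledge, that prediction had not been proved.

### 1.2 Mathematical formulation of the problem

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, and let $\beta=\dim_{\mathbb R}\mathbb K$. We write $X^\dagger$ for the adjoint, $|X|=(X^\dagger X)^{1/2}$ and $\langle X,Y\rangle=\operatorname{Re}\operatorname{Tr}(XY^\dagger)$. The Frobenius, nuclear, operator and largest-entry norms are $\|\cdot\|_2$, $\|\cdot\|_*$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_\infty$. We set $J=\mathbf 1\mathbf 1^\dagger$ and
$$\|H\|_{\rm cut}=\max_{\|u\|_\infty,\|v\|_\infty\le1}|u^\dagger Hv|,\qquad \mathcal B=\{Z\succeq0:Z_{ii}\le1\},\qquad \mathcal E=\{Z\succeq0:Z_{ii}=1\}.$$

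A standard Gaussian $g\in\mathbb K$ has $\mathbb E|g|^2=1$, and is circular if $\mathbb K=\mathbb C$. The *Gaussian ensemble* is the GOE or GUE with off-diagonal variance $1/n$. The letter $G$ denotes an $n\times m$ matrix of independent centered Gaussians in $\mathbb K$ of variance $1/n$. The constants $c,C>0$ are absolute, except in Section 6, where they depend on $\lambda$.

We observe a Hermitian $n\times n$ matrix $A=M+W$, where $M=\mathbb EA$. For a constraint $\mathcal C$, the oracle, the estimator and the excess risk are
$$Z^*\in\operatorname*{argmax}_{Z\in\mathcal C}\langle M,Z\rangle,\qquad \hat Z\in\operatorname*{argmax}_{Z\in\mathcal C}\langle A,Z\rangle,\qquad \mathcal R(Z)=\langle M,Z^*-Z\rangle.\tag{1.1}$$
Theorem 1 of [8] says that, if $\mathcal C$ is star-shaped at $Z^*$, then with probability at least $1-\Delta$
$$\mathcal R(\hat Z)\le r^*(\Delta):=\inf\Big\{r>0:\ \mathbb P\Big[\sup_{Z\in\mathcal C,\ \mathcal R(Z)\le r}\langle W,Z-Z^*\rangle\le r/2\Big]\ge1-\Delta\Big\}.\tag{1.2}$$

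### 1.3 Goal of the paper

We replace (1.2) by matching upper and lower bounds, under two assumptions on $\mathcal C$ and $W$ (Theorems 1 and 2). For synchronization the answer is an explicit fixed point in three scalar unknowns (Theorem 3). Section 4 applies these results to the models of [8].

## 2 Main general results for the statistical analysis of SDP estimators

The first assumption says that small entrywise violations of the constraint are cheap to repair.

**Assumption 1.** The set $\mathcal C\subset\mathcal B$ is nonempty, compact and convex. There is $\kappa\ge1$ such that, whenever $Z'\succeq0$ and $\|Z'-Z\|_\infty\le\epsilon$ for some $Z\in\mathcal C$, there is $Z''\in\mathcal C$ with $Z'-Z''\in\kappa\epsilon(\mathcal B-\mathcal B)$.

Every constraint used in [8] satisfies it.

- *Synchronization and MAX-CUT:* $\mathcal C=\mathcal E$. Take $Z'/(1+\epsilon)$ and raise its diagonal to $1$. This gives $\kappa=2$.
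- *Signed clustering:* $\mathcal C=\{Z\in\mathcal E:Z_{ij}\ge0\}$. Do the same with $(Z'+\epsilon J)/(1+2\epsilon)$. This gives $\kappa=3$.
- *Detection of $K$ communities:* $\mathcal C=\{Z\in\mathcal B:Z_{ij}\ge0,\ \sum Z_{ij}\le L\}$ with $L\ge n^2/K$. Take $(Z'+\epsilon J)/(1+2K\epsilon)$. This gives $\kappa=2K$.

**Assumption 2.** The entries $(W_{ij})_{i\le j}$ are independent and centered, and $n\mathbb EW_{ii}^2\le2$. For some $\gamma\in[n^{-1/2},1]$ and all $i<j$,
$$\big|n\mathbb E|W_{ij}|^2-1\big|\le\gamma,\qquad n\mathbb E|W_{ij}|^3\le\gamma,\qquad\text{and, if }\mathbb K=\mathbb C,\quad n|\mathbb EW_{ij}^2|\le\gamma.$$

**Theorem 1.** *Grant Assumptions 1 and 2. Let $\log n\le m\le n^{1/20}$ and $\varepsilon=\sqrt{(\log n)/m}+(\gamma\log^2n)^{1/8}$. For every Hermitian matrix $M$,*
$$\Big|\,\mathbb E\max_{Z\in\mathcal C}\langle M+W,Z\rangle-\mathbb E\max_{Z\in\mathcal C}\big(\langle M,Z\rangle+2\|ZG\|_*\big)\Big|\le C\kappa\varepsilon\,(n+\|M\|_{\rm cut}).$$

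Signal and noise are comparable when $\|M\|_{\rm cut}\asymp n$. The error is then $o(n)$ as soon as $\kappa\varepsilon\to0$. We have not optimized the exponents.

Theorem 1 plays the role for SDPs that the convex Gaussian min-max theorem [23] plays in regression. One direction is a Sudakov–Fernique inequality, and the reverse direction is the main work. Some condition like Assumption 1 is necessary. For $\mathcal C=\{0\preceq Z\preceq I\}$, $M=0$ and Gaussian noise, the two expectations have orders $n$ and $m$.

**Definition 1.** Let $F(t)=\mathbb E\max_{Z\in\mathcal C}\big(2\|ZG\|_*-t\mathcal R(Z)\big)$. For $0<\eta\le1/2$, set
$$r_-(\eta)=\frac{F(1)-F(1+\eta)}{\eta},\qquad r_+(\eta)=\frac{F(1-\eta)-F(1)}{\eta}.$$

**Theorem 2.** *In the setting of Theorem 1, let $\mathsf e=C\kappa\varepsilon(n+\|M\|_{\rm cut})+C\sqrt{n/\Delta}$. With probability at least $1-\Delta$, every maximizer $\hat Z$ satisfies*
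$$r_-(\eta)-\mathsf e/\eta\ \le\ \mathcal R(\hat Z)\ \le\ r_+(\eta)+\mathsf e/\eta.$$

**Proof of Theorem 2.** Let $\hat F(t)=\max_{\mathcal C}(\langle W,Z\rangle-t\mathcal R(Z))$. Then $\hat F(t)\ge\hat F(1)-(t-1)\mathcal R(\hat Z)$. So $\mathcal R(\hat Z)$ lies between the two quotients of Definition 1, computed with $\hat F$ in place of $F$.

The variable $\hat F(t)$ is $2$-Lipschitz in each $W_{ij}$, so the Efron–Stein inequality gives $\operatorname{Var}\hat F(t)\le Cn$. Now apply Chebyshev's inequality, and Theorem 1 with mean $tM$, at $t=1$ and $t=1\pm\eta$. ∎

Locating the excess risk through a deterministic variational problem is an idea of [3, 7]. What is new here is the identification of that problem in Theorem 1.

The two bounds match. The function $F$ is convex, and $F'$ has total variation at most $4\|M\|_{\rm cut}$. If $M$ is replaced by $\lambda M$, the integral of $r_+(\eta)-r_-(\eta)$ over $\lambda\in[1,2]$ is therefore at most $C\eta\|M\|_{\rm cut}$. Suppose that $\kappa=O(1)$, $\|M\|_{\rm cut}=O(n)$ and $\varepsilon\to0$, and take $\eta=\sqrt\varepsilon$. Then Theorem 2 determines $\mathcal R(\hat Z)$ up to $o(n)$, outside a set of signal strengths of vanishing measure.

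## 3 Revisiting a prediction from the synchronization literature [16]

Let $g$ be a standard Gaussian in $\mathbb K$. Given $\mu>0$, $0<q<1$ and $r>0$, put $h=\mu+\sqrt q\,g$. Define $\rho>0$ and $s\in\mathbb K$ by
$$\frac{|h|^2}{(\rho+r)^2}+\frac{1-q}{\rho^2}=1,\qquad s=\frac h{\rho+r}.\tag{3.1}$$
The fixed point equations of [16] are
$$\mu=\lambda\,\mathbb Es,\qquad q=\mathbb E|s|^2,\qquad r=\mathbb E\frac1\rho-\frac{\mathbb E[\bar gs]}{\sqrt q}.\tag{3.2}$$
These expectations are real, by symmetry under conjugation. For $\lambda>1$ put $a=\mu/\lambda$. For $\lambda\le1$ put $a=q=0$, $s=0$ and $\rho=1$. In both cases let $V=\mathbb E[\rho+1/\rho]$.

**Theorem 3.** *For every $\lambda>1$, the system (3.2) has exactly one solution with $\mu>0$, $0<q<1$ and $r>0$.*

*Fix $\lambda\ge0$ and let $x\in\mathbb K^n$ have entries of modulus one. Suppose that $\|M-\frac\lambda nxx^\dagger\|_{\rm cut}=o(n)$ and that Assumption 2 holds with $\gamma\to0$. Let $\hat Z\in\mathcal E$ maximize $\langle A,Z\rangle$ over $\mathcal E$ up to $o_{\mathbb P}(n)$. Then, in probability,*
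$$\frac1n\langle A,\hat Z\rangle\to V,\qquad\frac{x^\dagger\hat Zx}{n^2}\to a^2,\qquad\frac{\|\hat Z-xx^\dagger\|_2^2}{n^2}\to1+q^2-2a^2.$$

*If $\lambda>1$, let $\hat x$ be a top eigenvector of $\hat Z$ with $|\hat x|^2=n$ and $x^\dagger\hat x\ge0$. Then $\|\hat Z-q\hat x\hat x^\dagger\|_2=o_{\mathbb P}(n)$. The empirical law of $(\sqrt q\,\hat x_i\bar x_i)_{i\le n}$ converges in probability to the law of $s$, in the Wasserstein distance $\mathcal W_2$.*

In particular, the optimally rescaled eigenvector has asymptotic mean squared error $1-\mu^2/(\lambda^2q)$. This is the formula of [16].

Theorem 3 also shows what (1.2) loses. On the event appearing in (1.2), convexity gives $\langle W,Z-Z^*\rangle\le\frac12\max(r,\mathcal R(Z))$ on $\mathcal C$. Hence $r^*(\Delta)$ also bounds the excess risk of the estimator built from $M+\tau W$, for every $0<\tau<2$. For $1<\lambda<2$, taking $\tau=\lambda$ gives $r^*(\Delta)\ge(1-o(1))\lambda n$. That is the excess risk of the identity matrix, whereas the true excess risk is $(1-a^2+o_{\mathbb P}(1))\lambda n$.

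## 4 Contributions of the paper to clustering and synchronization

### 4.1 Application to signed clustering

In the signed block model of [8], each pair of nodes is observed with probability $\delta$. The observed sign is positive with probability $p_{\rm in}>1/2$ inside a community and $p_{\rm out}<1/2$ across communities. From the signed adjacency matrix $A^0$, form
$$A=\frac{A^0-\delta(p_{\rm in}+p_{\rm out}-1)J}{\sqrt d},\qquad d=n\delta,\qquad\lambda_n=(p_{\rm in}-p_{\rm out})\sqrt d.$$
In the ordinary block model, with edge probabilities $p_{\rm in}>p_{\rm out}$ of average $\bar p$, form instead
$$A=\frac{A^0-\bar pJ}{\sqrt d},\qquad d=n\bar p(1-\bar p),\qquad\lambda_n=\frac{n(p_{\rm in}-p_{\rm out})}{2\sqrt d}.$$

In both models $M_{ij}=\pm\lambda_n/n$ off the diagonal and $M_{ii}=O(d^{-1/2})$. If $\lambda_n$ is bounded, the off-diagonal variances are $(1+O(d^{-1/2}))/n$ and $|W_{ij}|\le2d^{-1/2}$. So Assumption 2 holds with $\gamma=O(d^{-1/2})$.

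Theorem 2 therefore applies to the signed clustering estimator of [8], with $\mathsf e=o(n)$ once $d\gg\log^4n$. The number and sizes of the communities are arbitrary. For two communities and the constraint $\mathcal E$, Theorem 3 gives an explicit answer.

**Corollary 1.** *Consider either model with two communities of any sizes. Suppose that $\lambda_n\to\lambda>1$ and that $d\to\infty$, however slowly. Classify the nodes by the signs of a top eigenvector of $\hat Z\in\operatorname{argmax}_{\mathcal E}\langle A,Z\rangle$. Up to a global swap of labels, the misclassified fraction converges in probability to $\mathbb P(\mu+\sqrt q\,g<0)$.*

### 4.2 Application to angular group synchronization

In the model of [8], $A$ is Hermitian, $A_{ii}=1$, and $A_{ij}=e^{\iota\sigma g_{ij}}x_i\bar x_j$ for $i<j$. Here $|x_i|=1$ and the $g_{ij}$ are independent real standard Gaussians. The constraint is the complex set $\mathcal E$, and $Z^*=xx^\dagger$.

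**Theorem 4.** *Let $\sigma=\sigma_n>0$, and suppose that $\lambda_n=\sqrt{n/(e^{\sigma^2}-1)}\to\lambda\in[0,\infty]$. Then*
$$\mathcal R(\hat Z)=(1+o_{\mathbb P}(1))\,e^{-\sigma^2/2}\times\begin{cases}(1-a^2)\,n^2&\text{if }\lambda<\infty,\\ n\sinh(\sigma^2)&\text{if }\lambda=\infty,\end{cases}$$
*where $a=a(\lambda)$ is defined in Section 3 with $\mathbb K=\mathbb C$.*

Along subsequences, this covers every noise level. The case $\lambda=\infty$ is the analogue of [13] for multiplicative noise.

At a fixed confidence level, the bound stated in Theorem 4 of the April 2020 version of [8] has order $\sigma^2n$. That order is right for bounded $\sigma$ but too small for large $\sigma$. A factor $n(n-1)/2$ is missing in front of $1-e^{-\sigma^2}$ in Section 6.2 there.

## 5 Proof of Theorem 1 (Gaussian comparison)

We may assume that $n$ is large. Until the last step of Section 5.3, $W$ is the Gaussian ensemble. The standard tools and Lemmas 2 and 3 are in the Annex.

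### 5.1 The upper bound

**Proposition 1.** *If $\mathcal X\subset\mathbb K^{n\times m}$ is compact and $f$ is continuous, then*
$$\mathbb E\max_{X\in\mathcal X}\big(f(X)+\langle W,XX^\dagger\rangle\big)\le\mathbb E\max_{X\in\mathcal X}\big(f(X)+2\langle G|X|,X\rangle\big).$$

*Proof.* The increments between $X$ and $Y$ have variances $\frac2{\beta n}\|XX^\dagger-YY^\dagger\|_2^2$ and $\frac4{\beta n}\big\|X|X|-Y|Y|\big\|_2^2$. The modulus of $|X|X^\dagger$ is $XX^\dagger$. So the first variance is at most the second, by (8.2). Apply the Sudakov–Fernique inequality. ∎

Collins and Yamagishi [9] use a related comparison for spectral edges. The same observation on the modulus gives
$$\max_{R\text{ unitary}}\langle G|XR|,XR\rangle=\big\||X|X^\dagger G\big\|_*=\|XX^\dagger G\|_*.\tag{5.1}$$

### 5.2 The lower bound

The next result says that the bound of Proposition 1 is attained near the convex hull, whatever the set $\mathcal X$.

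**Proposition 2.** *Let $\log n\le m\le2n^{1/20}$. Let $\mathcal X$ be a finite set of $n\times m$ matrices whose rows have norm at most one. There are random matrices $Z'\succeq0$ and $\bar Z\in\operatorname{conv}\{XX^\dagger:X\in\mathcal X\}$ such that $\mathbb E\|Z'-\bar Z\|_\infty^2\le C(\log n)/m$ and*
$$\mathbb E\langle M+W,Z'\rangle\ge\mathbb E\max_{X\in\mathcal X}\big(\langle M,XX^\dagger\rangle+2\langle G|X|,X\rangle\big)-Cn/\sqrt m.$$

We first reveal $W$ in a few directions, until the auxiliary maximizer has no preferred direction left. We then generate independent maximizers, each from the image under $W$ of the previous one. The proof borrows Gaussian conditioning from Bolthausen [4] and orthogonal increments from Subag [22] and Montanari [19]. Conditioning until a covariance is small is also a known device; see Eldan [10].

*Proof.* Divide every $X$ by $\sqrt n$, so that $\|X\|_2\le1$. Let $w$ be the expected maximum after this scaling. Put $f(X)=\langle M,XX^\dagger\rangle$ and $\delta=m^{-8}$. We use two facts.

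**(F1)** Choose orthonormal vectors one after another, each as a function of independent randomness and of the images under $W$ of the earlier ones. Let $P$ project onto the vectors whose images have been revealed. Given what has been revealed, $P^\perp WP^\perp$ is distributed as $P^\perp W'P^\perp$, where $W'$ is an independent copy of $W$. This follows by induction from rotation invariance.

**(F2)** Consider a process $c(X)+2\langle G,B_X\rangle$ with $\|B_X\|_2\le1$. Suppose its maximum over $\mathcal Y$ is attained in $\mathcal Y'\subset\mathcal Y$ with probability at least $\pi$. Then restricting to $\mathcal Y'$ lowers the expected maximum by at most $C\sqrt{\log(1/\pi)/n}$. Indeed, the difference of the two maxima is $4$-Lipschitz in $G$ and vanishes with probability at least $\pi$, so Gaussian concentration bounds its mean.

**Step 1: states.** A *state* consists of orthonormal vectors $e_1,\dots,e_k$ whose images have been revealed, together with a nonempty set $\mathcal Y\subset\mathcal X$. We require every entry of $X^\dagger X$, and of each $e_j^\dagger X$, to vary by at most $n^{-10}$ on $\mathcal Y$. Let $P$ project onto the span of the $e_j$. Pick $X_0\in\mathcal Y$, and put $Y=PX_0$, $S=|P^\perp X_0|$ and
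$$\Psi=\langle WY,Y\rangle+\mathbb E_G\max_{X\in\mathcal Y}\big(f(X)+2\langle WY+GS,P^\perp X\rangle\big).\tag{5.2}$$

We will always have $k\le2/\delta$. By the second inequality in (8.2), every $X\in\mathcal Y$ satisfies $\|PX-Y\|_2\le n^{-4}$ and $\||P^\perp X|-S\|_2\le n^{-4}$. Errors from these two approximations, including a change of $X_0$, will be called *negligible*. Their total expected contribution below is $O(1/n)$.

To start, take $k=0$ and split $\mathcal X$ into at most $n^{Cm^2}$ cells according to $X^\dagger X$. By (F2), one cell gives a state with $\Psi\ge w-Cm\sqrt{(\log n)/n}$.

**Step 2: refinement.** Let $X(G)$ be the maximizer in (5.2), with ties broken in a fixed order. Let $U=P^\perp X(G)$. We stop if
$$\|\mathbb E_GUU^\dagger\|_{\rm op}\le\delta.\tag{5.3}$$

Otherwise there is a unit vector $e$ with $Pe=0$ and $\mathbb E_G\|e^\dagger X(G)\|_2^2>\delta$. Then $\|e^\dagger X(G)\|_2^2\ge\delta/2$ with probability at least $\delta/2$. Split the corresponding part of $\mathcal Y$ into at most $n^{Cm}$ cells according to $e^\dagger X$. One cell $\mathcal Y'$ contains $X(G)$ with probability at least $n^{-Cm}$. Reveal $We$ and pass to the state $(e_1,\dots,e_k,e;\mathcal Y')$, whose quantities we mark with primes.

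To compare the two states, take $X_0\in\mathcal Y'$ in both and put $z=e^\dagger X_0$. Then $Y'=Y+ez$ and $S^2=S'^2+z^\dagger z$. By (F1), given the past, $P'^\perp(Wez+GS')$ has the law of $P'^\perp GS$. Also $\langle Wez,ez\rangle$ is centered. Hence
$$\mathbb E[\Psi'\mid\text{past}]=\langle WY,Y\rangle+2\langle WY,ez\rangle+\mathbb E_G\max_{X\in\mathcal Y'}\big(f(X)+2\langle WY+GS,P'^\perp X\rangle\big).$$

On $\mathcal Y'$ we have $P'^\perp X=P^\perp X-ez$ up to a negligible error, and $\langle GS,ez\rangle$ is centered. So the right side is (5.2) with the maximum restricted to $\mathcal Y'$. By (F2), it is at least $\Psi-C\sqrt{m(\log n)/n}$.

Every surviving $X$ satisfies $\|e_j^\dagger X\|_2^2\ge\delta/2$ for all $j$. So we stop within $2/\delta$ steps, and the final state satisfies
$$\mathbb E\Psi\ge w-Cm^9/\sqrt n\ge w-C/m.\tag{5.4}$$

In the final state put $\bar X=\mathbb E_GX(G)$, $\bar Z=\mathbb E_GX(G)X(G)^\dagger$ and $\chi=\mathbb E_G\langle GS,U\rangle$. By (5.3), $\|\mathbb E_GU\|_2^2\le m\delta$. Since $\bar X=Y+\mathbb E_GU$ up to a negligible error,
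$$\Psi=\langle W\bar X,\bar X\rangle+\langle M,\bar Z\rangle+2\chi+O(m\delta\|W\|_{\rm op}).\tag{5.5}$$

**Step 3: independent maximizers.** In this step, expectations are conditional on the final state. Let $\Pi_0=P$ and let $G_1$ be a fresh copy of $G$. For $t=1,\dots,m^4$, put $X_t=X(G_t)$ and $U_t=P^\perp X_t$. Take a polar decomposition $\Pi_{t-1}^\perp X_t=O_tS_t$, where $O_t$ has $m$ orthonormal columns in the range of $\Pi_{t-1}^\perp$. With a fresh copy $G_t'$ of $G$, set
$$\Pi_t=\Pi_{t-1}+O_tO_t^\dagger,\qquad G_{t+1}=\Pi_t^\perp WO_t+\Pi_tG_t',\qquad D_t=O_tS.$$
By (F1), the $G_t$ are independent copies of $G$. Hence the $X_t$ are i.i.d.

The projection $\Pi_{t-1}-P$ has rank at most $m^5$ and is independent of $U_t$. So (5.3) gives $\mathbb E\|\Pi_{t-1}U_t\|_2^2\le m^5\delta=m^{-3}$. By (8.2), $\|S_t-|U_t|\|_2\le\|\Pi_{t-1}U_t\|_2$. Therefore
$$\mathbb E\|D_t-U_t\|_2^2+\mathbb E\|D_t-(X_t-\bar X)\|_2^2\le Cm^{-3}.\tag{5.6}$$

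By (F1), $\mathbb E\langle WD_t,D_t\rangle=0$. For $j<t$ we have $\Pi_jD_t=0$, and so
$$\mathbb E\langle WD_j,D_t\rangle=\mathbb E\langle G_{j+1}S,D_t\rangle=\chi\,\mathbb 1_{\{t=j+1\}}+O(m^{-3/2}).\tag{5.7}$$
The last equality uses (5.6) to replace $D_t$ by $U_t$, which is independent of $G_{j+1}$ unless $t=j+1$.

**Step 4: the matrix $Z'$.** Cut $\{1,\dots,m^4\}$ into $m^3$ consecutive blocks $I_l$ of length $m$. Define
$$B_l=\frac1{\sqrt m}\sum_{t\in I_l}(X_t-\bar X),\qquad\tilde B_l=\frac1{\sqrt m}\sum_{t\in I_l}D_t,\qquad Z'=\bar X\bar X^\dagger+\frac1{m^3}\sum_lB_lB_l^\dagger.$$

Given the final state, the $B_l$ are i.i.d. and $Z'$ has mean $\bar Z$. The entries of $B_lB_l^\dagger$ are bounded by $4m/n$. Hoeffding's inequality and a union bound give $\mathbb E\|Z'-\bar Z\|_\infty^2\le C(\log n)/(mn^2)$.

By (5.7), $\mathbb E\langle W\tilde B_l,\tilde B_l\rangle=2\mathbb E\chi+O(m^{-1/2})$. We have $\|\tilde B_l\|_2\le1$ and $\|B_l\|_2\le2\sqrt m$, and (5.6) gives $\mathbb E\|B_l-\tilde B_l\|_2^2\le Cm^{-2}$. Since $\mathbb E\|W\|_{\rm op}^2\le C$, replacing $\tilde B_l$ by $B_l$ costs $O(m^{-1/2})$. With (5.4) and (5.5), we get
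$$\mathbb E\langle M+W,Z'\rangle\ge\mathbb E\Psi-Cm^{-1/2}\ge w-Cm^{-1/2}.$$
Undoing the scaling proves the proposition. ∎

### 5.3 End of the proof of Theorem 1

Let $\epsilon_k=C\sqrt{(\log n)/k}$ be as in Lemma 2. Let $\mathcal X(k,\epsilon)$ be the set of $X\in\mathbb K^{n\times k}$ such that $XX^\dagger$ is within entrywise distance $\epsilon$ of $\mathcal C$. By Assumption 1 and (8.1), each such $X$ has a partner $Z''\in\mathcal C$ with
$$|\langle H,XX^\dagger-Z''\rangle|\le4\kappa\epsilon\|H\|_{\rm cut}\ \text{ for all }H,\qquad\|XX^\dagger-Z''\|_*\le2\kappa\epsilon n.\tag{5.8}$$
Together with Lemma 2(a), this gives, for $k\ge\log n$,
$$\Big|\max_{\mathcal C}\langle A,Z\rangle-\max_{\mathcal X(k,\epsilon_k)}\langle A,XX^\dagger\rangle\Big|\le4\kappa\epsilon_k\|A\|_{\rm cut}.\tag{5.9}$$
The rows in these sets are bounded by an absolute constant, so Proposition 2 and Lemma 3 apply after rescaling.

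**Upper bound.** Apply (5.9) with $k=m$, then Proposition 1 and (5.1). Return to $\mathcal C$ by (5.8), using $\mathbb E\|G\|_{\rm op}\le C$ and $\mathbb E\|W\|_{\rm cut}\le Cn$.

**Lower bound.** Fix $G$ and $Z\in\mathcal C$. Let $\Pi$ project onto the column space of $Z^{1/2}G$. Put $Z_1=Z^{1/2}\Pi Z^{1/2}$ and $Z_2=Z-Z_1$. Then $\operatorname{rank}Z_1\le m$, $Z_2\in\mathcal B$ and $Z_2G=0$.

Apply Lemma 2(a) to $Z_2$, with $H=M$ and $k=m$. The matrix $Z_1+Z_2'$ equals $XX^\dagger$ for some $X\in\mathcal X(2m,\epsilon_m)$, and $XX^\dagger G=ZG$. Append $m$ independent columns to $G$ to form $\tilde G$. This can only increase the nuclear norm, so (5.1) gives
$$\mathbb E\max_{\mathcal C}\big(\langle M,Z\rangle+2\|ZG\|_*\big)\le\mathbb E\max_{\mathcal X(2m,\epsilon_m)}\big(\langle M,XX^\dagger\rangle+2\langle\tilde G|X|,X\rangle\big)+\epsilon_m\|M\|_{\rm cut}.$$

Apply Proposition 2 to any finite subset of $\mathcal X(2m,\epsilon_m)$. Since $\mathcal C$ is convex, $Z'$ is within entrywise distance $\epsilon_m+\|Z'-\bar Z\|_\infty$ of $\mathcal C$. By (5.8), Cauchy–Schwarz and $\|W\|_{\rm cut}\le n\|W\|_{\rm op}$,
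$$\mathbb E\langle A,Z'\rangle\le\mathbb E\max_{\mathcal C}\langle A,Z\rangle+C\kappa\epsilon_m(n+\|M\|_{\rm cut}).$$
Taking the supremum over finite subsets completes the Gaussian case.

**General noise.** Let $\epsilon=(\gamma\log^2n)^{1/8}$. If $\epsilon>1$, the theorem is trivial by (8.1) and Lemma 3. Otherwise take $k=\lceil\epsilon^{-2}\log n\rceil$, so that $\epsilon_k+(k^2\gamma)^{1/4}\le C\epsilon$. By (5.9) and Lemma 3, replacing $W$ by the Gaussian ensemble changes the expected maximum by at most $C\kappa\epsilon(n+\|M\|_{\rm cut})$. ∎

## 6 Proof of Theorem 3 (synchronization)

Put
$$p=\sqrt{1-q},\qquad\psi=1/\rho,\qquad b=\mathbb E\psi,\qquad\varsigma=|s|,\qquad t=\sqrt{1-\varsigma^2}=p\psi,\qquad\vartheta=1/(\rho+r).$$
We regard $\psi,\varsigma,t,\vartheta$ as functions of $y=|h|$. Differentiating $y=\varsigma(r+p/t)$ gives
$$\varsigma'=\frac1{r+\rho/t^2}\le\min(\vartheta,t^2\psi),\qquad\psi'=-\frac{\varsigma\varsigma'\psi}{t^2},\qquad\frac\varsigma y=\vartheta\le\frac1{p+r}.\tag{6.1}$$
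For a Lipschitz field $\Xi$ on $\mathbb K\simeq\mathbb R^\beta$, Gaussian integration by parts gives
$$\frac{\operatorname{Re}\mathbb E[\bar g\,\Xi(h)]}{\sqrt q}=\frac1\beta\,\mathbb E\operatorname{div}\Xi(h).\quad\text{In particular,}\quad\frac{\mathbb E[\bar gs]}{\sqrt q}=\frac1\beta\,\mathbb E[\varsigma'+(\beta-1)\vartheta].\tag{6.2}$$
These formulas also hold when $r=0$.

### 6.1 Existence of the fixed point

Let $\lambda>1$. For $\mu\ge0$, $0\le q\le1$ and $r\ge0$, define
$$\Phi(\mu,q,r)=-\frac{\mu^2}\lambda+rq+\mathbb E\max_{|z|\le1}\Big(2\operatorname{Re}(\bar hz)-r|z|^2+2p\sqrt{1-|z|^2}\Big),\qquad\varphi(\mu,q)=\inf_{r\ge0}\Phi.$$
The function $\varphi$ is upper semicontinuous. Taking $r=0$ gives $\varphi\le-\mu^2/\lambda+2\sqrt{1+\mu^2}$, so $\varphi$ attains its maximum. Every random $z$ with $|z|\le1$ and $\mathbb E|z|^2\le q$ gives
$$\varphi(\mu,q)\ge-\mu^2/\lambda+2\operatorname{Re}\mathbb E[\bar hz]+2p\,\mathbb E\sqrt{1-|z|^2}.\tag{6.3}$$

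*The maximum has $\mu>0$ and $q>0$.* If $\mu=0$, the bound above gives $\varphi\le2$. The same holds if $q=0$, by letting $r\to\infty$. Take a bounded $\phi$ with $\mathbb E|\phi|^2=1$ and $\mathbb E\phi>0$, close in $L^2$ to $\sqrt{1-\lambda^{-2}}+g/\lambda$. With $z=\sqrt q\,\phi$ and $\mu=\lambda\mathbb Ez$, the right side of (6.3) is
$$2+q\big(\lambda(\mathbb E\phi)^2+2\operatorname{Re}\mathbb E[\bar g\phi]-2\big)+O(q^2).$$
The bracket is close to $\lambda+1/\lambda-2>0$, so $\max\varphi>2$.

*The maximum has $q<1$.* Put $h_1=\mu+g$, so that $\varphi(\mu,1)\le-\mu^2/\lambda+2\mathbb E|h_1|$. Let $\psi_0=1/(|h_1|+\epsilon)$ and $c_0=\operatorname{Re}\mathbb E[\bar gh_1/|h_1|]$. As $\epsilon\to0$, we have $\mathbb E\psi_0^2\to\infty$ and $\mathbb E\psi_0\to\mathbb E|h_1|^{-1}$. The latter limit is infinite if $\beta=1$. If $\beta=2$, it equals $2c_0$ by integration by parts.

Fix $\epsilon$ with $\mathbb E\psi_0^2\ge1$ and $\mathbb E\psi_0>c_0$. For small $p$, the choice $z=\sqrt{1-p^2\psi_0^2}\,h_1/|h_1|$ is allowed in (6.3). It gives
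$$\varphi(\mu,1-p^2)\ge\varphi(\mu,1)+p^2\big(2\mathbb E\psi_0-\mathbb E[|h_1|\psi_0^2]-c_0\big)+O(p^4).$$
The bracket is at least $\mathbb E\psi_0-c_0>0$.

*Stationarity.* For $0<q<1$, the inner maximizer in $\Phi$ is $z=s$. The function $\Phi$ is $C^1$ there, with
$$\partial_\mu\Phi=2(\mathbb Es-\mu/\lambda),\qquad\partial_q\Phi=r+\mathbb E[\bar gs]/\sqrt q-b,\qquad\partial_r\Phi=q-\mathbb E|s|^2.$$
The last derivative increases strictly to $q$ as $r\to\infty$. So the minimizing $r$ is unique and locally bounded. By Danskin's envelope theorem, $\partial_\mu\Phi=\partial_q\Phi=0$ at the maximum of $\varphi$.

By (6.1) and (6.2), $\mathbb E[\bar gs]/\sqrt q<b$, so $r>0$. Hence $\partial_r\Phi=0$ as well, and (3.2) holds.

From now on, if $\lambda>1$, we fix any solution of (3.2). Averaging (3.1) shows that $\mathbb E\psi^2=1$.

### 6.2 Curvature of the objective function

Let $\lambda>1$. For a bounded function $\phi$ of $g$, put $\ell(\phi)=\mathbb E[\bar s\phi]/\sqrt q$ and
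$$\mathcal Q(\phi)=\mathbb E[\rho|\phi|^2]+b|\ell(\phi)|^2-2\operatorname{Re}\big(\overline{\ell(\phi)}\,\mathbb E[\bar g\phi]\big)-\lambda|\mathbb E\phi|^2.$$

**Lemma 1.** *There is $c>0$ such that $\mathcal Q(\phi)\ge c\,\mathbb E|\phi-\ell(\phi)s/\sqrt q|^2$ for all bounded $\phi$.*

*Proof.* By (3.2), the Hermitian form associated with $\mathcal Q$ satisfies
$$\mathcal Q(s,\phi)=\mathbb E\big[\big((\rho+r)\bar s-\bar h\big)\phi\big]=0.$$
Since $\ell(s)=\sqrt q$, we may therefore assume that $\ell(\phi)=0$. Define the real numbers
$$A_1=\mathbb E[\psi s],\qquad A_2=\mathbb E[\psi\varsigma^2],\qquad B_1=-\frac{\mathbb E[\bar g\psi]}{\sqrt q},\qquad B_2=\frac{\mathbb E[\bar gs\psi]}{\sqrt q}.$$
Cauchy–Schwarz gives
$$|\mathbb E\phi|^2=\big|\mathbb E[(1-\bar sA_1/A_2)\phi]\big|^2\le(b-A_1^2/A_2)\,\mathbb E[\rho|\phi|^2].$$
As $\rho\ge p$, it suffices to show that $A_1^2>(b-1/\lambda)A_2$.

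Take expectations in the identity $s+r\psi s=\psi h$, first as it stands and then after multiplying by $\bar s$. This gives
$$\mu(b-1/\lambda)=rA_1+qB_1,\qquad\mu A_1=rA_2+q(1-B_2).$$
Hence $\mu\big(A_1^2-(b-1/\lambda)A_2\big)=q\big((1-B_2)A_1-B_1A_2\big)$. It now suffices to prove
$$A_1>0,\qquad\beta B_1<A_1/b,\qquad\beta(1-B_2)\ge A_2/b.\tag{6.4}$$

Let $T(y)=\mathbb E\big[\operatorname{Re}h/|h|\ \big|\ |h|=y\big]$. Given $|h|=y$, the direction $h/|h|$ has the uniform law tilted by $\exp\big((\beta\mu y/q)\operatorname{Re}h/|h|\big)$. So $T$ is positive and increasing, and $A_1=\mathbb E[T\varsigma\psi]>0$. By (6.1) and (6.2),
$$\beta B_1=-\mathbb E[T\psi']<\mathbb E[T\varsigma\psi^2]\le\frac{\mathbb E[T\varsigma\psi]\ \mathbb E\psi^2}{\mathbb E\psi}=\frac{A_1}b.$$
The last inequality is Chebyshev's association inequality under the probability measure $\psi\,d\mathbb P/b$. It applies because $T\varsigma$ increases and $\psi$ decreases.

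For the third claim, note that $\mathbb E\varsigma'\le\mathbb E[t^2\psi]\le\mathbb Et^2/p=p$. So (3.2) and (6.2) give $\beta(b-r)\le p+(\beta-1)b$, that is,
$$b\le p+\beta r.\tag{6.5}$$
We also have the pointwise bounds
$$(\varsigma\psi)'=(2-t^{-2})\varsigma'\psi\le t^2\vartheta\psi,\qquad\vartheta\psi=\psi^2-r\vartheta\psi^2\le\psi^2-\frac rp\,t^2\vartheta\psi.$$
Put $c_1=\max\{0,\,1-(\beta-1)r/p\}$. Then $c_1(p+\beta r)\le p+r$. Using (6.2), (6.1) and (6.5) in turn,
$$\beta B_2=\mathbb E\big[(\varsigma\psi)'+(\beta-1)\vartheta\psi\big]\le\beta-1+\frac{c_1\mathbb E[t^2\psi]}{p+r}\le\beta-1+\frac{\mathbb E[t^2\psi]}b=\beta-\frac{A_2}b.$$
This proves (6.4). ∎

Now let $v$ be a random unit vector in $\mathbb K^k$, coupled in any way with a standard Gaussian vector $\zeta\in\mathbb K^k$. Put $Q=\mathbb Evv^\dagger$, $\Gamma=Q^{1/2}\zeta$ and
$$\mathcal J=\lambda|\mathbb Ev|^2+2\,\mathbb E\langle\Gamma,v\rangle,\qquad\mathsf d=\mathcal W_2\big(\operatorname{law}(v^\dagger\mathbb Ev),\operatorname{law}(as)\big)+\big|\|Q\|_2-q\big|.$$

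**Proposition 3.** *For every $\lambda\ge0$ there is $c_\lambda>0$, independent of $k$ and of the coupling, such that $\mathcal J+c_\lambda\mathsf d^4\le V$.*

The proof is a dual certificate in the spirit of Celentano's comparison after message passing [6]. Brouwer's theorem takes the place of the iteration.

*Proof.* Put $\epsilon=V-\mathcal J$, which is at most $C$. First let $\lambda>1$.

**Choice of $g$.** Let $\zeta_0$ be an independent standard Gaussian. For $z$ in the unit ball of $\mathbb K^k$, put $g_z=z^\dagger\zeta+\sqrt{1-|z|^2}\,\zeta_0$. Write $v=Q^{1/2}\tilde v$ with $\mathbb E\tilde v\tilde v^\dagger\preceq I$. The map $z\mapsto\mathbb E[\tilde v\,\overline{s(g_z)}]/\sqrt q$ is continuous, and it preserves the ball by Cauchy–Schwarz. By Brouwer's theorem it has a fixed point $z$. With $g=g_z$ we get
$$\mathbb E[\Gamma\bar g]=\mathbb E[v\bar s]/\sqrt q=:\alpha.$$
Thus $\xi=\Gamma-\alpha g$ is Gaussian and independent of $g$. Its covariance $\Sigma$ has trace $1-|\alpha|^2$.

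**The slack.** Let $\phi=\mathbb E[v\mid g]$, with coordinates $\phi_j$. Then $\ell(\phi_j)=\alpha_j$. Since $|v|=1$,
$$V=\mathbb E[\rho|\phi|^2]+\mathbb E[\rho|v-\phi|^2]+b|\alpha|^2+\mathbb E[\psi|\xi|^2].$$
Also $\mathbb E\langle\Gamma,v\rangle=\langle\alpha,\mathbb E[\bar g\phi]\rangle+\mathbb E\langle\xi,v-\phi\rangle$. Therefore
$$\epsilon=\sum_j\mathcal Q(\phi_j)+\mathbb E\big[\rho\,|v-\phi-\psi\xi|^2\big].$$
Put $u=\alpha/\sqrt q$ and $\omega=su+\psi\xi$. Lemma 1 gives $\epsilon\ge0$ and $\mathbb E|v-\omega|^2\le C\epsilon$.

**The unit norm.** It follows that $\mathbb E\big||\omega|^2-1\big|\le C\sqrt\epsilon$. Given $g$, the variable $|\omega|^2-1$ is a Gaussian polynomial of degree at most two. Its conditional mean is
$$\varsigma^2(|u|^2-1)+\psi^2(\operatorname{Tr}\Sigma-p^2),$$
and its conditional variance is at least $\psi^4\|\Sigma\|_2^2$. The $L^1$ and $L^2$ norms of such polynomials are equivalent. The functions $\varsigma^2$ and $\psi^2$ are linearly independent, since $\varsigma^2+p^2\psi^2=1$ and $\psi$ is not constant. Hence
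$$\|\Sigma\|_2+\big||u|^2-1\big|\le C\sqrt\epsilon.$$

We have $\mathbb E\omega\omega^\dagger=quu^\dagger+\Sigma$ and $\mathbb E\omega=au$. So $|\|Q\|_2-q|\le C\sqrt\epsilon$, and
$$\|v^\dagger\mathbb Ev-a\bar s\|_{L^2}\le C\sqrt\epsilon+a(u^\dagger\Sigma u)^{1/2}\le C\epsilon^{1/4}.$$
Since $\bar s$ and $s$ have the same law, $\mathsf d\le C\epsilon^{1/4}$.

**The case $\lambda\le1$.** Put $\omega=\mathbb Ev+\Gamma$. Expanding the square gives $\epsilon=\mathbb E|v-\omega|^2+(1-\lambda)|\mathbb Ev|^2$. The polynomial $|\omega|^2-1$ has mean $|\mathbb Ev|^2$ and variance at least $\|Q\|_2^2$. As above, $|\mathbb Ev|^2+\|Q\|_2\le C\sqrt\epsilon$, so $\mathsf d\le C\epsilon^{1/4}$. ∎

### 6.3 End of the proof of Theorem 3

Conjugation by $\operatorname{diag}(x)$ preserves $\mathcal E$ and Assumption 2. With (8.1), we may therefore assume that $x=\mathbf 1$ and $M=\lambda J/n$. For $Z\in\mathcal E$, let $\pi_Z$ be the empirical law of the entries of $Z\mathbf 1/n$. Put
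$$\mathsf d(Z)=\mathcal W_2(\pi_Z,\operatorname{law}(as))+\big|\|Z\|_2/n-q\big|,\qquad H_\theta=\max_{Z\in\mathcal E}\big(\langle A,Z\rangle/n+\theta\,\mathsf d(Z)^4\big).$$
The function $\mathsf d$ is bounded, and it is $2$-Lipschitz for the norm $\|\cdot\|_2/n$.

**Upper bound.** Fix $k$. By Lemma 2(b), restricting to rank at most $k$ changes $\mathbb EH_{c_\lambda}$ by $O(k^{-1/2})$. By Lemma 3, we may then take $W$ Gaussian, at a cost $o(1)$. Apply Proposition 1 with $k$ columns.

Write the rows of $X$ as $v_i^\dagger$ and those of $G$ as $\zeta_i^\dagger/\sqrt n$. With $Q=X^\dagger X/n$, the resulting objective is
$$\lambda\Big|\frac1n\sum_iv_i\Big|^2+\frac2n\sum_i\langle Q^{1/2}\zeta_i,v_i\rangle+c_\lambda\mathsf d(XX^\dagger)^4.\tag{6.6}$$

Let $w_n$ be the $\mathcal W_2$ distance from the empirical law of the $\zeta_i$ to the standard Gaussian law. Since $k$ is fixed, $\mathbb Ew_n\to0$. Couple a uniform index $i$ with a standard Gaussian $\zeta$ so as to achieve this distance, and put $v=v_i$. Then $\mathsf d(XX^\dagger)$ equals the quantity $\mathsf d$ of Proposition 3. So (6.6) is at most $V+2w_n$, for every $X$. Letting $n\to\infty$ and then $k\to\infty$ gives $\limsup\mathbb EH_{c_\lambda}\le V$.

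**Lower bound.** By Lemmas 2(b) and 3, we may again take $W$ Gaussian. Apply Theorem 1 with $m=\lfloor n^{1/20}\rfloor$, and keep only the first $k$ columns of $G$.

Write $\zeta=(g,\zeta')\in\mathbb K\times\mathbb K^{k-1}$ and $v(\zeta)=(s,\,t\zeta'/|\zeta'|)$. Test with the matrix $X$ whose rows are $v(\zeta_i)^\dagger$. Here $Q=\operatorname{diag}\big(q,\frac{p^2}{k-1}I\big)$. By (5.1) and the law of large numbers,
$$\liminf\mathbb EH_0\ge\lambda a^2+2\sqrt q\,\mathbb E[\bar gs]+2p^2b\,\frac{\mathbb E|\zeta'|}{\sqrt{k-1}}.$$

As $k\to\infty$, the right side tends to $V$. This is immediate for $\lambda\le1$. For $\lambda>1$, equations (3.1) and (3.2) give
$$\mathbb E\rho=\mathbb E[\rho\varsigma^2]+p^2b=\lambda a^2+q(b-r)-rq+p^2b.$$
So $V=\lambda a^2+2q(b-r)+2p^2b$, which is the limit above.

**Conclusion.** Since $H_0\le H_{c_\lambda}$, both expectations tend to $V$ and $H_{c_\lambda}-H_0\to0$ in $L^1$. By Efron–Stein, $H_0\to V$ in probability. Moreover,
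$$c_\lambda\mathsf d(\hat Z)^4\le H_{c_\lambda}-H_0+o_{\mathbb P}(1)=o_{\mathbb P}(1).$$
Thus $\mathbf 1^\dagger\hat Z\mathbf 1/n^2\to a\,\mathbb Es=a^2$ and $\|\hat Z\|_2/n\to q$. This gives the three limits.

For $\lambda>1$, put $z=\hat Z\mathbf 1/(\mathbf 1^\dagger\hat Z\mathbf 1)^{1/2}$. The empirical law of its entries tends to that of $s$ in $\mathcal W_2$, so $|z|^2/n\to q$. Cauchy–Schwarz gives $\hat Z\succeq zz^\dagger$, and hence
$$\|\hat Z-zz^\dagger\|_2^2\le\|\hat Z\|_2^2-|z|^4=o_{\mathbb P}(n^2).$$
Since $\mathbf 1^\dagger z/n\to a>0$, the Davis–Kahan theorem gives $|\sqrt q\,\hat x-z|=o_{\mathbb P}(\sqrt n)$. The claims about $\hat x$ follow.

Finally, the argument applies to any solution of (3.2), and identifies $q$ and $a^2$ as limits of the same random variables. So $q$ and $\mu$ are unique. Then $r$ is unique, because $\mathbb E|s|^2$ decreases strictly in $r$. ∎

## 7 Proof of Theorem 4 (angular synchronization)

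We may take $x=\mathbf 1$. Put $\nu=e^{-\sigma^2/2}$, $w=1-\nu^2$ and $N=A-\mathbb EA$. Then $\mathbb EA=\nu J+(1-\nu)I$ and $\mathcal R(Z)=\nu(n^2-\mathbf 1^\dagger Z\mathbf 1)$. For $i\ne j$,
$$\mathbb E|N_{ij}|^2=w,\qquad\mathbb EN_{ij}^2=-\nu^2w,\qquad\mathbb E(\operatorname{Im}N_{ij})^2=\nu^2\sinh(\sigma^2),\qquad\mathbb E|N_{ij}|^4\le Cw^2.$$
The last bound follows from $|N_{ij}|\le\min(2,\,\sigma|g_{ij}|+\sigma^2/2)$.

If $\lambda<\infty$, then $\nu^2=O(1/n)$ and Theorem 3 applies to $A/\sqrt{nw}$. The claim follows because $a^2\le q<1$.

Now let $\lambda=\infty$. Put $L=n/\lambda_n^2=e^{\sigma^2}-1$, so that $L/2\le\sinh(\sigma^2)\le L$. Put $y=N\mathbf 1/(\nu n)$ and $\theta=\operatorname{Im}y$. Latała's inequality and the moment bounds give
$$\frac{\|N\|_{\rm op}}{\nu n}=O_{\mathbb P}(\lambda_n^{-1}),\quad|y|^2=O_{\mathbb P}(L),\quad\sum_i|y_i|^4=O_{\mathbb P}(L\lambda_n^{-2}),\quad|\theta|^2=(1+o_{\mathbb P}(1))\sinh(\sigma^2).$$
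The last estimate is Chebyshev's inequality. The squared row sums of $\operatorname{Im}N$ have variances $O(n^2w^2)$, and their covariances are $O(w^2)$ because two rows share only one variable.

Let $X$ have unit rows. Put $D=X-\mathbf 1e_1^\dagger$, where $e_1$ is the first basis vector. Let $D_i$ be the rows of $D$, and $D_{\rm av}$ their average. Then $\operatorname{Re}D_{i1}=-\|D_i\|_2^2/2$ and $\mathcal R(XX^\dagger)/(\nu n)=\|D\|_2^2-n\|D_{\rm av}\|_2^2$. Therefore
$$\Lambda(X):=\frac{\langle A,XX^\dagger-J\rangle}{\nu n}=-\|D\|_2^2+n\|D_{\rm av}\|_2^2+2\operatorname{Re}\sum_i\bar y_iD_{i1}+\frac{\langle N,DD^\dagger\rangle}{\nu n}.\tag{7.1}$$

Since $\|D_i\|_2\le2$, Hölder's inequality gives $\sum|y_i|\|D_i\|_2^2\le C(\sum|y_i|^4)^{1/4}\|D\|_2^{3/2}$. So, whenever $\|D\|_2^2=O_{\mathbb P}(L)$,
$$\Lambda(X)=|\theta|^2-\|D-\iota\theta e_1^\dagger\|_2^2+n\|D_{\rm av}\|_2^2+o_{\mathbb P}(L).\tag{7.2}$$
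The rows $X_i=e^{\iota\theta_i}e_1^\dagger$ give $\Lambda\ge|\theta|^2-o_{\mathbb P}(L)$, because $\sum\theta_i^4=o_{\mathbb P}(L)$.

Factor $\hat Z=XX^\dagger$ so that the average row of $X$ is a nonnegative multiple of $e_1^\dagger$. Then $n\|D_{\rm av}\|_2^2=\|D\|_2^4/(4n)\le\|D\|_2^2/2$. As $\Lambda(X)\ge0$, (7.1) gives $\|D\|_2^2=O_{\mathbb P}(L)$. Hence $n\|D_{\rm av}\|_2^2=o_{\mathbb P}(L)$.

Optimality and (7.2) now force $\|D-\iota\theta e_1^\dagger\|_2^2=o_{\mathbb P}(L)$. Thus $\mathcal R(\hat Z)=\nu n(|\theta|^2+o_{\mathbb P}(L))$, as claimed. ∎

## 8 Annex: standard tools, rank reduction and universality

We use the usual concentration, symmetrization and contraction inequalities [5, 24], together with the following results.

*Grothendieck's inequality* [24] (and its complex version). For vectors $u_i,v_j$ in a Hilbert space,
$$\Big|\sum_{i,j}H_{ij}\,(u_i,v_j)\Big|\le2\|H\|_{\rm cut}\max_i\|u_i\|\max_j\|v_j\|.\tag{8.1}$$

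*The Araki–Yamagami [1] and Powers–Størmer [21] inequalities.* For matrices $B,B'$ of the same size, and for $S,S'\succeq0$,
$$\big\||B|-|B'|\big\|_2\le\sqrt2\,\|B-B'\|_2,\qquad\|S-S'\|_2^2\le\|S^2-S'^2\|_*.\tag{8.2}$$

*The Sudakov–Fernique inequality.* Of two Gaussian processes with the same mean function, the one whose increments have larger variances has the larger expected supremum.

*Gaussian hypercontractivity.* A polynomial $P$ of degree at most two in Gaussian variables satisfies $\|P\|_{L^2}\le9\|P\|_{L^1}$.

*Latała's inequality* [17]. An $n\times n$ matrix with independent centered entries of fourth moment at most $w^2$ has expected operator norm at most $C\sqrt{nw}$. We apply it to triangular parts.

The next two lemmas adapt the rank reduction and Lindeberg arguments of Montanari and Sen [20]. Repairing a positive semi-definite matrix so as to meet sign constraints appears in [2].

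**Lemma 2.** *Let $Z\in\mathcal B$ and let $H$ be Hermitian.*

*(a) Let $k\ge\log n$ and $\epsilon_k=C\sqrt{(\log n)/k}$. There is $Z'\succeq0$ of rank at most $k$ with $\ker Z\subset\ker Z'$, $\|Z'-Z\|_\infty\le\epsilon_k$ and $\langle H,Z'-Z\rangle\ge-\epsilon_k\|H\|_{\rm cut}$.*

*(b) If $Z\in\mathcal E$ and $k\ge1$, there is a random $Z'\in\mathcal E$ of rank at most $k$ with $\mathbb E\|Z'-Z\|_2\le Cn/\sqrt k$ and $|\mathbb E\langle H,Z'-Z\rangle|\le C\|H\|_{\rm cut}/\sqrt k$.*

*Proof.* Let $X$ have $k$ independent centered Gaussian columns with covariance $Z/k$. Then $\mathbb EXX^\dagger=Z$, and each entry of $XX^\dagger$ has variance at most $2/k$.

(a) By Bernstein's inequality, the event $\Omega=\{\|XX^\dagger-Z\|_\infty\le\epsilon_k\}$ has probability at least $1-n^{-10}$. The variable $\langle H,XX^\dagger-Z\rangle$ is centered. By Cauchy–Schwarz, its integral over $\Omega^c$, and hence over $\Omega$, is at most $n^{-3}\sqrt{2/k}\,\|H\|_\infty$ in absolute value. So some outcome in $\Omega$ has the required properties.

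(b) Normalize the rows of $X$ to get $X'$, and put $Z'=X'X'^\dagger$. Each row moves by at most $\sqrt{2/k}$ in $L^2$. Cauchy–Schwarz gives the first bound. Inequality (8.1), applied in the Hilbert space of square-integrable random vectors, gives the second. ∎

**Lemma 3.** *Under Assumption 2, $\mathbb E\|W\|_{\rm cut}\le Cn$. Let $\mathcal X$ be a set of $n\times k$ matrices whose rows have norm at most one, and let $f$ be bounded. Replacing $W$ by the Gaussian ensemble changes $\mathbb E\sup_{\mathcal X}\big(f(X)+\langle W,XX^\dagger\rangle\big)$ by at most $Cn(k^2\gamma)^{1/4}$.*

*Proof.* For the first claim, it suffices to treat a real matrix with independent centered entries of variance at most $2/n$. Call its rows $T_i$. Symmetrization and contraction, with independent signs $\epsilon_i$, give
$$\mathbb E\max_{\|u\|_\infty\le1}\sum_i|\langle T_i,u\rangle|\le\sqrt2\,n+2\,\mathbb E\Big\|\sum_i\epsilon_iT_i\Big\|_{\ell_1}\le3\sqrt2\,n.$$

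For the second claim, put $\eta=(k^2\gamma)^{1/4}$. We may assume that $\eta\le1$. Removing the diagonal of $W$ costs $O(\sqrt n)$. Round each row of $X$ to an $\eta$-net of the unit ball, of size at most $(3/\eta)^{2k}$. Give each rounded matrix the supremum of $f$ over its preimages. By (8.1), this costs $Cn\eta$.

Replace the maximum by $\Theta^{-1}\log\sum\exp(\Theta\,\cdot)$, with $\Theta=k\eta^{-3/2}$. This costs at most $2nk\log(3/\eta)/\Theta\le Cn\eta$. The second and third derivatives of the smoothed maximum in any $W_{ij}$ are $O(\Theta^2)$.

Now replace the entries by Gaussian ones, one at a time. By Taylor's formula and Assumption 2, each replacement costs $O(\Theta^2\gamma/n)$. The total is $O(n\Theta^2\gamma)=O(n\eta)$. ∎

## 9 Conclusions and future work

When signal and noise are comparable, Theorems 1 and 2 replace the one-sided bound (1.2) by a leading-order characterization. Theorem 3 evaluates it for $\mathbb Z_2$ and $U(1)$ synchronization at all signal strengths.

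Three limitations remain.

- The error in Theorem 2 is additive, so (1.2) remains the appropriate tool for exact recovery.
- The noise variances must be asymptotically equal. This excludes the masked MAX-CUT model of [8] on a general graph.
- Graphs of bounded average degree are not covered. Fan and Montanari [11] show that the normalized SDP value of such an Erdős–Rényi graph is strictly below $2$, so a different formula is needed there.
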